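\documentclass[journal,onecolumn]{IEEEtran}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{col}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newcommand{\1}{\mathds{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\tX}{\tilde{X}}
\newcommand{\tY}{\tilde{Y}}
\newcommand{\tP}{\tilde{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Uncomputability of the Parallel Repetition Exponent for Two-Prover Games}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the parallel repetition of classical two-prover games. Raz's theorem shows that the winning probability decays exponentially, but it has been open whether the exponent, or equivalently the amortized value of the game, can be computed. We prove that it cannot. Even for games with independent uniform questions, no algorithm approximates the amortized value within any constant factor. The proof is a reduction from the subgroup tests of Bowen, Chapman, Lubotzky and Vidick. Its converse part uses the change-of-measure argument and, following Takeuchi and Watanabe, counts the soft Markov constraint as a part of the exponent. The resulting bound has the sharp leading constant, and we show that every strategy that nearly attains it encodes a finite permutation action. As an application, we prove that the strong converse exponent of the two-user discrete memoryless multiple access channel is also uncomputable, although the capacity region of this channel has a single-letter formula.
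\end{abstract}

\section{Introduction}\label{sec:intro}
In a two-prover game $G$, a verifier sends one question to Alice and one to Bob, and accepts or rejects their answers. The provers cannot communicate. In the parallel repetition $G^n$, they receive $n$ independent pairs of questions at once and must win every copy.

The parallel repetition theorem \cite{Raz98} is an exponential strong converse for this problem: if the optimal winning probability $\omega(G)$ is below one, then $\omega(G^n)$ vanishes exponentially. The theorem does not identify the base of the exponential,
\begin{align*}
\omega_\infty(G)=\lim_{n\to\infty}\omega(G^n)^{1/n},
\end{align*}
which is called the amortized value. This number can exceed $\omega(G)$, because an answer in one copy may depend on the questions in the others.

Exhaustive search over strategies approximates $\omega_\infty(G)$ from below, but gives no rule for stopping. We ask whether any algorithm computes $\omega_\infty(G)$ to a prescribed accuracy, and we show that the answer is no. We then obtain the same answer for the strong converse exponent of the multiple access channel (MAC).

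\subsection{Related Work}
Feige \cite{Fei91} and Feige and Verbitsky \cite{FV02} gave games in which the provers gain by quoting the questions of other copies, so that a single lucky event wins several copies. Upper bounds on the amortized value were derived by Feige and Lov\'asz \cite{FL92}, Raz \cite{Raz98}, Holenstein \cite{Hol09}, and Dinur and Steurer \cite{DS14}. Barak et al.\ \cite{BHH08} derived lower bounds for unique games, and Ambainis \cite{Amb26} reports that their bound is exact for the CHSH game. The computability of the amortized value belongs to a family of questions about tensor powers; see \cite{GKS16,STW20}. Information complexity \cite{BS16} and non-interactive simulation of binary targets \cite{GKS16} turned out to be computable to any accuracy. For the amortized value, we know of no earlier algorithm or impossibility result.

For entangled provers, the value of a single copy is already uncomputable \cite{JNV20}. Bowen, Chapman, Lubotzky and Vidick \cite{BCLV24} and Bowen, Chapman and Vidick \cite{BCV25} proved a counterpart for finite permutation actions, which is the starting point of our reduction.

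The change-of-measure argument for strong converses is due to Gu and Effros \cite{GE09}. Tyagi and Watanabe \cite{TW20} combined it with the soft Markov constraint of Oohama \cite{Oo18}. Takeuchi and Watanabe \cite{TW22} saw that this constraint, kept with coefficient one, is an actual cost, and thereby found the exact exponent of source coding with encoded side information. Watanabe \cite{Wat25} did the same for the Wyner--Ziv problem. At rate zero, his formula gives a single-letter expression for the amortized value of games in which only one prover answers.

For a single-user channel, the strong converse exponent is known from Arimoto \cite{Ari73} and Dueck and K\"orner \cite{DK79}. For the MAC, the capacity region \cite{Ahl71,Lia72} and the strong converse \cite{Due81,Ahl82} are classical, while the exponent has remained undetermined.

\subsection{Main Contribution}
First, we reduce the halting problem to the approximation of $\omega_\infty(G)$. Our game uses the quoting mechanism of \cite{Fei91,FV02} to reward the provers for arranging the $n$ copies into a graph. A local rule on this graph encodes a subgroup test.

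Second, we prove that there is no other way to collect the full reward. Conditioned on data revealed separately by the two provers, their views are independent. After the change of measure this Markov chain fails. As in \cite{TW22}, we charge the failure to the exponent in full. This gives the exact leading constant, which is essential here, since the graph is recovered from near-equality in the bound.

Finally, we transfer the result to the MAC. Thus the exact exponents of \cite{TW22,Wat25} have no computable analogue for this channel.

\subsection{Paper Organization}
Section \ref{sec:pre} fixes notation and states the two theorems that we import. Section \ref{sec:main} gives the main theorem and the game, and Section \ref{sec:comp} draws the consequence for computable bounds. The main theorem is proved in Section \ref{sec:proof} and applied to the MAC in Section \ref{sec:mac}. Section \ref{sec:concl} lists what remains open.

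\section{Preliminaries}\label{sec:pre}
\subsection{Notations}
All alphabets are finite, logarithms are natural, and $[n]=\{1,\dots,n\}$. We write $u_S=(u_j)_{j\in S}$ for a subsequence and $\triangle$ for the symmetric difference. Entropy, mutual information and divergence are denoted by $H(X)$, $I(X\wedge Y)$ and $D(\tP\|P)$. Besides the chain rule and Pinsker's inequality, we use the standard bounds
\begin{align}
D(\tP\|P)\ge\E_{\tP}\ln\Phi-\ln\E_P\Phi,\qquad
\tP(\mathcal E)\le\frac{D(\tP\|P)+\ln2}{\ln(1/P(\mathcal E))}\label{eq:dv}
\end{align}
for a function $\Phi\ge0$ and an event $\mathcal E$. If $X-Z-Y$ is a Markov chain, then any $(\tX,\tY,\tilde Z)$ satisfies
\begin{align}
D(P_{\tX\tY|\tilde Z}\|P_{XY|Z}|P_{\tilde Z})\ge I(\tX\wedge\tY|\tilde Z).\label{eq:soft}
\end{align}
The right side is the soft Markov constraint. Constants hidden in $O(\cdot)$ are absolute.

\subsection{Two-Prover Games}
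A game $G$ consists of question sets $\cQ_1,\cQ_2$, answer sets $\cA_1,\cA_2$, and a rational acceptance probability
\begin{align*}
\sV:\cQ_1\times\cQ_2\times\cA_1\times\cA_2\to[0,1].
\end{align*}
Throughout, the two questions are independent and uniform; that is, all our games are free games. The predicate is \emph{deterministic} if $\sV$ takes values in $\{0,1\}$. A strategy for $G^n$ is a pair of maps $\cQ_p^n\to\cA_p^n$, $p=1,2$, and
\begin{align*}
\omega(G^n)=\max\ \E\prod_{a=1}^n\sV_a,
\end{align*}
where $\sV_a$ is the acceptance probability in copy $a$. Randomized strategies do no better. By supermultiplicativity, $\omega_\infty(G)=\sup_n\omega(G^n)^{1/n}$.

\subsection{Subgroup Tests and Boolean Functions}
Let $\Sigma$ be a nonempty finite set, let $\Gamma$ be a ball of radius at least one about the identity $1$ in the free group on $\Sigma$, and let $\cF$ be a family of subsets of $\Gamma$. A \emph{finite action} is a right action of this free group on some $[n]$. A point $a$ is \emph{accepted} if $\{\gamma\in\Gamma:a\cdot\gamma=a\}\in\cF$.

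\begin{thm}[\cite{BCLV24,BCV25}]\label{thm:bclv}
An algorithm maps each Turing machine to $(\Sigma,\Gamma,\cF)$ and a rational $\lambda\in(0,1]$ with the following properties. If the machine halts, then all points of some finite action are accepted. Otherwise, in every finite action, at least a fraction $\lambda$ of the points are not accepted.
\end{thm}
This is the reduction of \cite[Section 7]{BCLV24}, whose Theorem 7.4 is proved in \cite{BCV25}. We have taken $\Gamma$ to contain the words of all the challenges there, and $\cF$ to consist of the subsets passing all of them. We may assume that some member of $\cF$ contains $1$, since otherwise the machine is known not to halt.

We also use the Friedgut--Kalai--Naor theorem for a biased measure.
\begin{thm}[\cite{FKN02,Nay14}]\label{thm:fkn}
Let $B$ contain each element of $[K]$ independently with probability $1/3$. Let $f(B)\in\{0,1\}$ have Fourier coefficients $\hat f(C)$, $C\subseteq[K]$, with respect to this measure. There is a Boolean function $f'$ of at most one coordinate with $\Pr(f(B)\ne f'(B))=O(\sum_{|C|\ge2}\hat f(C)^2)$.
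\end{thm}

\section{Main Result}\label{sec:main}
\begin{thm}\label{thm:main}
An algorithm maps each Turing machine to a free game $G$ with a deterministic predicate and to rationals $\alpha_1>\alpha_2>0$ such that $\omega_\infty(G)\ge\alpha_1$ if the machine halts, and $\omega_\infty(G)\le\alpha_2$ otherwise.
\end{thm}

The proof is given in Section \ref{sec:proof}. Since the halting problem is undecidable and each $\omega(G^n)$ is computable, we obtain the following.
\begin{col}
No algorithm, given $G$ and a rational $\delta>0$, outputs $\omega_\infty(G)$ within $\delta$. No computable function $n=n(G,\delta)$ guarantees $\omega(G^n)^{1/n}\ge\omega_\infty(G)-\delta$.
\end{col}

We now describe the game. Its predicate is randomized; the randomness is removed in Section \ref{sec:det}.

\subsection{Construction of the Game}\label{sec:game}
Take $(\Sigma,\Gamma,\cF,\lambda)$ from Theorem \ref{thm:bclv}. Put $\Sigma^\pm=\Sigma\cup\Sigma^{-1}$ and $d=|\Sigma^\pm|$. For a sufficiently small absolute constant $c_0$, fix rationals
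\begin{align}
0<\eps\le c_0\left(\frac{\lambda}{d|\Gamma|}\right)^{10},\qquad\eta=\eps^4.\label{eq:eps}
\end{align}
Let $N$ be a large power of two, $L=\ln N$ and $m=(\log_2N)^2$.

Alice's question consists of an \emph{identifier} $z\in[m]$ and \emph{salts} $r_g\in[N]$, $g\in\Sigma^\pm$. She answers with a labeling $c:\Gamma\to[m]$ and numbers $r'_g\in[N]$. Her answer is \emph{valid} if $c(1)=z$ and $c^{-1}(z)\in\cF$. Every question has a valid answer. Bob's question consists of salts $s_g\in[N]$, and he answers with numbers $s'_g\in[N]$. For each $g\in\Sigma$, the verifier forms the \emph{names}
\begin{align*}
u_g&=\big(g,\ (c(\gamma))_{\gamma\in\Gamma\cap g\Gamma},\ r_g,\ r'_g\big),&v_g&=(s_g,s'_g),\\
u_{g^{-1}}&=\big(g,\ (c(g^{-1}\gamma))_{\gamma\in\Gamma\cap g\Gamma},\ r'_{g^{-1}},\ r_{g^{-1}}\big),&v_{g^{-1}}&=(s'_{g^{-1}},s_{g^{-1}}).
\end{align*}
They lie in $\cU=\bigcup_{g\in\Sigma}\{g\}\times[m]^{\Gamma\cap g\Gamma}\times[N]^2$ and $\cV=[N]^2$. We take $N$ so large that
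\begin{align}
d/\eps^2\le\ln m\le\eta L,\qquad|\Gamma|\le\eta m,\qquad\ln|\cU|\le(2+\eta)L.\label{eq:N}
\end{align}
With the function $h:\cU\times\cV\to\{\pm1\}$ of Lemma \ref{lem:hash} below, set
\begin{align}
\sV=\1[\text{Alice's answer is valid}]\prod_{g\in\Sigma^\pm}\frac{1+\eps h(u_g,v_g)}{1+\eps}.\label{eq:pred}
\end{align}
We call this game $G_0$. Its two thresholds will be
\begin{align*}
\kappa_i=\left(\frac{1+\eps^2-i\eps^3}{(1+\eps)^2}\right)^{d/2},\qquad i=1,2.
\end{align*}

The idea is as follows. An unpredictable factor $1+\eps h$ has mean about $1$, whereas two factors with the same names have a product with mean about $1+\eps^2$. A name has room for only two salts, so the provers should match the factors in pairs. Matched names must carry the same labels, and this makes the labelings describe the graph of the matching.

\subsection{The Function $h$}
Call a nonnegative measure on $\cU^2$ or $\cV^2$ \emph{light} if its total mass is at most $1$ and each value of the first coordinate has mass at most $1/m$. We need $h$ to be a two-source extractor \cite{CG88} with a non-malleability property \cite{CG14}. The proof is the usual random construction.

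\begin{lem}\label{lem:hash}
For all large $N$, there is an $h$ such that all light measures $\mu$ on $\cU^2$ and $\nu$ on $\cV^2$ satisfy
\begin{align}
\Big|\sum\mu(u,u')\nu(v,v')h(u,v)\Big|&\le\eta,\label{eq:h1}\\
\Big|\sum_{u\ne u'}\mu(u,u')\nu(v,v')h(u,v)h(u',v')\Big|&\le\eta.\label{eq:h2}
\end{align}
Such $N$ and $h$ can be found by an algorithm.
\end{lem}
\begin{IEEEproof}
By bilinearity, it suffices to check the extreme light measures. Each of them puts mass $1/m$ on at most $m$ pairs with distinct first coordinates. There are $e^{O(mL)}$ choices for the two measures, so the property is a finite check.

Choose $h$ uniformly at random. In \eqref{eq:h2}, the arrows $u\to u'$ form a loopless graph of out-degree at most one, which is $3$-colorable. Fix a color class and condition on the rows of $h$ outside it. The at most $m^2$ products $h(u,v)h(u',v')$ with $u$ in this class are then independent uniform signs. By Hoeffding's inequality, their sum exceeds $\eta m^2/3$ in absolute value with probability at most $2e^{-\eta^2m^2/18}$. The same bound applies to the sum in \eqref{eq:h1}. Since $m/L\to\infty$, the union bound succeeds for large $N$.
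\end{IEEEproof}

\section{Comparison to Computable Bounds}\label{sec:comp}
A function $\Psi$ of games is \emph{approximable from above} if an algorithm, given $G$, lists rationals whose infimum is $\Psi(G)$. This covers every bound that can be evaluated to arbitrary accuracy, and also the limit of every computable hierarchy of upper bounds. No such function is tight, even up to a constant factor.

\begin{pro}
If $\Psi$ is approximable from above, there is no constant $C$ such that $\omega_\infty(G)/C\le\Psi(G)\le C\omega_\infty(G)$ for all free games with deterministic predicates.
\end{pro}
\begin{IEEEproof}
Suppose that $C$ exists; we may take it to be an integer. In Theorem \ref{thm:main}, choose $k$ with $C\alpha_2^k<\alpha_1^k/C$. Since $\omega_\infty(G^k)=\omega_\infty(G)^k$, the machine fails to halt if and only if $\Psi(G^k)<\alpha_1^k/C$. The non-halting machines could therefore be enumerated, which is impossible.
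\end{IEEEproof}

\section{Proof of the Main Theorem}\label{sec:proof}
In $G_0^n$, a \emph{test} is a pair $j=(a,g)\in[n]\times\Sigma^\pm$. We identify the set of tests with $[M]$, where $M=dn$. Test $j$ has salts $r_j,s_j$, names $u_j,v_j$, and outcome $h_j=h(u_j,v_j)$. For a given $j$, the name $u_j$ determines $r_j$, and $v_j$ determines $s_j$.

\subsection{Direct Part}
Suppose that the machine halts, and take an action on $[n]$ in which all points are accepted. In copy $a$, the provers answer
\begin{align*}
c_a(\gamma)=z_{a\cdot\gamma},\qquad r'_{(a,g)}=r_{(a\cdot g,g^{-1})},\qquad s'_{(a,g)}=s_{(a\cdot g,g^{-1})}.
\end{align*}
All answers are valid if $z_{a\cdot\gamma}\ne z_a$ whenever $\gamma\in\Gamma$ and $a\cdot\gamma\ne a$. Drawing the identifiers one at a time shows that this has probability at least $(1-|\Gamma|/m)^n\ge(1-\eta)^{M/2}$.

Fix such identifiers. The tests $(a,g)$ and $(a\cdot g,g^{-1})$ have the same names. The $M/2$ pairs of this form use disjoint sets of salts and are thus independent. Within a pair, $u_j$ and $v_j$ are independent and uniform on sets of size $N^2\ge m$. Hence \eqref{eq:h1} gives $\E(1+\eps h_j)^2\ge1+\eps^2-2\eps\eta$. Since
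\begin{align*}
(1-\eta)(1+\eps^2-2\eps\eta)\ge1+\eps^2-\eps^3,
\end{align*}
we obtain $\omega_\infty(G_0)\ge\omega(G_0^n)^{1/n}\ge\kappa_1$.

\subsection{Converse Part}
Alice's \emph{view} $X$ is her sequence of $n$ questions together with valid answers. Bob's view $Y$ is his sequence of questions and answers. A product law $P=P_X\times P_Y$ is \emph{admissible} if, for each prover, every question sequence has probability at most $e^M$ times its uniform probability. The factor $e^M$ is needed only in Section \ref{sec:mac}.

\begin{pro}\label{pro:conv}
If the machine does not halt, then for all large $n$ and all admissible $P$,
\begin{align}
\E_P\prod_{j=1}^M(1+\eps h_j)\le(1+\eps^2-2\eps^3)^{M/2}.\label{eq:conv}
\end{align}
\end{pro}
Replacing invalid answers by valid ones can only help the provers. The proposition therefore gives $\omega_\infty(G_0)\le\kappa_2$.

We prepare four lemmas. Fix an admissible $P$, and let $n$ be large in terms of the game. We write $(\tX,\tY)$ for views with a changed law $\tP$, and put
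\begin{align*}
D=D(\tP\|P),\qquad W=\{j:h_j=1\}.
\end{align*}
Unless $P$ is indicated, names, salts and $W$ refer to $(\tX,\tY)$. Statements about Alice hold equally for Bob.

Let $\Omega$ be any random variable that determines a set $\cI\subseteq[M]$. Under $P$, each value of $r_\cI$ has probability at most $e^MN^{-|\cI|}$ when $\cI$ is fixed. By data processing,
\begin{align}
H(r_\cI|\Omega)\ge L\,\E|\cI|-D(P_{\tX|\Omega}\|P_X|P_\Omega)-M.\label{eq:ent}
\end{align}
Adding one random subset of $[M]$ to $\Omega$ raises the divergence here by at most $M\ln2$.

Given a set $\cR$ of Alice's views, call a name $u$ \emph{heavy} for test $j$ if $P(u_j=u|X\in\cR)>1/m$. A test has fewer than $m$ heavy names. Apply \eqref{eq:ent} to the law $P_X(\cdot|\cR)$, with $\Omega=\cI$ the set of tests whose names are heavy. Since $H(r_\cI|\cI)\le M\ln m$, we get
\begin{align}
\sum_jP(u_j\text{ is heavy}\,|\,X\in\cR)\le\frac1L\ln\frac1{P_X(\cR)}+3\eta M.\label{eq:heavy}
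\end{align}
Our sets will have the form $\cR=\{x:\psi(x,\Omega)=\psi(\tX,\Omega)\}$, where $\psi$ takes at most $\Lambda$ values for each value of $\Omega$. In that case $\E\ln(1/P_X(\cR))$ is the conditional entropy of $\psi$ plus its conditional divergence, so
\begin{align}
\E\ln\frac1{P_X(\cR)}\le\ln\Lambda+D(P_{\tX|\Omega}\|P_X|P_\Omega).\label{eq:reveal}
\end{align}

Now let $\cI\subseteq[M]$ be a function of Alice's view; the main case is $\cI=[M]$. For $S\subseteq[M]$, let $\cR_1$ be the set of Alice's views with the same $(\cI,u_S)$ as $\tX$, and let $\cR_2$ be the set of Bob's views with the same $v_S$ as $\tY$. Define
\begin{gather*}
T_1(S)=\{j:u_j\text{ is heavy given }\cR_1\},\qquad T_2(S)=\{j:v_j\text{ is heavy given }\cR_2\},\\
T(S)=T_1(S)\cap T_2(S)\cap W\cap\cI.
\end{gather*}
The first lemma is the sharp bound on the exponent.

\begin{lem}\label{lem:sample}
Suppose that $D\le M$, and that $|\cI|=\sigma>0$ and $|\cI\cap W|=w\ge\sigma/2$ are constant under $\tP$. Given $(\tX,\tY)$, let $J_1,J_2,\dots$ be independent and uniform on $\cI\cap W$, and put $t(k)=\E|T(\{J_1,\dots,J_k\})|$. For $K\le\sigma$ and $0\le\theta\le1/2$,
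\begin{align}
D\ge K\ln\frac{2w}\sigma-(1+\theta^2)\frac{K^2}\sigma+\frac{2\theta}\sigma\sum_{k=0}^{K-1}(2k-t(k))-O(\eta M).\label{eq:sample}
\end{align}
\end{lem}
\begin{IEEEproof}
Consider a reference experiment in which the views have law $P$ and the $J_k$ are uniform on $\cI$. With $K$ samples, the divergence between the two experiments is $D+K\ln(\sigma/w)$. Put $Z_k=(J_k,u_{J_k},v_{J_k})$, and let $\delta_k$ be the conditional divergence of $Z_{k+1}$ given $(\cI,Z^k)$. By the chain rule,
\begin{align}
D+K\ln(\sigma/w)\ge\sum_{k<K}\delta_k.\label{eq:chain}
\end{align}
In the reference experiment, $X-(\cI,Z^k)-Y$ is a Markov chain: with $S=\{J_1,\dots,J_k\}$, the conditional law of the views is $P_X(\cdot|\cR_1)\times P_Y(\cdot|\cR_2)$. Thus $\delta_k$ contains the soft Markov constraint for the next two names. We show that it costs about $\ln2$ unless both names are heavy.

Fix $(\cI,Z^k)$ and $j\in\cI$, and let $\mu,\nu$ be the reference laws of $u_j,v_j$. Put
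\begin{align*}
\Lambda_1=\Big\{u:\sum_{v\text{ not heavy}}\nu(v)h(u,v)>\eta\Big\},\qquad
\Lambda_2=\Big\{v:\sum_{u\text{ not heavy}}\mu(u)h(u,v)>\eta\Big\}.
\end{align*}
By \eqref{eq:h1}, both sets have fewer than $m$ elements. We divide the pairs $(u,v)$ into three classes. A pair is \emph{determined} if both names are heavy. It is \emph{exceptional} if $v$ is not heavy and $u\in\Lambda_1$, or if $v$ is heavy, $u$ is not, and $v\in\Lambda_2$. Otherwise it is \emph{fresh}. The sum of $\mu(u)\nu(v)h(u,v)$ over fresh pairs is at most $2\eta$.

Exceptional pairs are rare under $\tP$. Indeed, $\Lambda_1$ depends only on $(j,S,\tY)$. Let $\cI'=\{j\in\cI:u_j\in\Lambda_1\}$ and $\Omega=(\cI',S,\tY)$. Then $H(r_{\cI'}|\Omega)\le M\ln m$, and the divergence in \eqref{eq:ent} is at most $D+2M\ln2$. Hence $\E|\cI'|=O(\eta M)$. The same holds for $\Lambda_2$, so $Z_{k+1}$ is exceptional with probability $O(\eta M/\sigma)$.

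Let $\Phi$ be $\1[h(u,v)=1]$ multiplied by $2$ on fresh pairs, by $1$ on exceptional pairs, and by $2e^{-\theta}$ on determined pairs. Its mean under $\mu\times\nu$ is at most
\begin{align*}
1+2\eta+(2e^{-\theta}-1)\,\mu(\text{heavy names}).
\end{align*}
Use \eqref{eq:heavy} and \eqref{eq:reveal} with $\Omega=S$ and $\Lambda=2^M|\cU|^k$. They show that $\mu(\text{heavy names})$, averaged over uniform $j\in\cI$ and over the changed law of $(\cI,Z^k)$, is at most $(2k+O(\eta M))/\sigma$. In the changed experiment, $h_{J_{k+1}}=1$ always, and the pair is determined with probability $t(k)/w\le2t(k)/\sigma$. Since $0\le2e^{-\theta}-1\le1-2\theta+\theta^2$, the first bound in \eqref{eq:dv} and $\ln(1+x)\le x$ give
\begin{align*}
\delta_k\ge\ln2-\frac{2\theta t(k)}\sigma-(1-2\theta+\theta^2)\frac{2k}\sigma-O\Big(\frac{\eta M}\sigma\Big).
\end{align*}
Substituting this into \eqref{eq:chain} proves the lemma.
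\end{IEEEproof}

In particular, Alice cannot cheaply single out a large set of tests with outcome $1$.
\begin{lem}\label{lem:select}
For every $\tP$ and every $\cI\subseteq[M]$ that is a function of Alice's view,
\begin{align*}
\E|\cI|\le10\,\E|\cI\setminus W|+12D+O(\eta M).
\end{align*}
\end{lem}
\begin{IEEEproof}
Conditioning on $\sigma=|\cI|$ and $w=|\cI\cap W|$ raises the average divergence by at most $2\ln(M+1)\le\eta M$. So assume that both are constant. The claim is trivial if $\sigma=0$, $w<0.9\sigma$ or $D>M$. Otherwise \eqref{eq:sample} with $\theta=0$ and $K=\lfloor\sigma/4\rfloor$ gives $D\ge(\frac14\ln1.8-\frac1{16})\sigma-O(\eta M)\ge\sigma/12-O(\eta M)$.
\end{IEEEproof}

The next lemma expresses the fact that a name holds only two salts.
\begin{lem}\label{lem:count}
Let $D\le M$ and $\cI=[M]$. Let $S_1,S_2,S_3\subseteq[M]$ be random sets, arbitrarily dependent on $(\tX,\tY)$, with union $S$. For $p=1,2$,
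\begin{align}
\E|T_p(S)\cup T_p(S_1)\cup T_p(S_2)\cup T_p(S_3)|&\le2\E|S|+O(\eta M),\label{eq:c1}\\
\E|T_p(S)|+\E|T_p(S_1)\cap T_p(S_2)|&\le2\sum_{l=1}^3\E|S_l|+O(\eta M).\label{eq:c2}
\end{align}
\end{lem}
\begin{IEEEproof}
Take $p=1$, and let $\Omega$ list the three sets $S_l$ and the four sets $T_1(\cdot)$. By \eqref{eq:ent}, $H(r_C|\Omega)\ge L\E|C|-O(M)$ for every set $C$ determined by $\Omega$. If $S'$ is $S$ or one of the $S_l$, then $(S',u_{S'})$ determines the lists of heavy names. Thus $H(r_{T_1(S')}|u_{S'},\Omega)\le\eta LM$. Also $H(u_{S'}|\Omega)\le2L\E|S'|+\eta LM$. These three bounds give \eqref{eq:c1}.

For $C=T_1(S_1)\cap T_1(S_2)$, submodularity gives
\begin{align*}
H(u_S|\Omega)&\le H(u_{S_1},r_C|\Omega)+H(u_{S_2},r_C|\Omega)-H(r_C|\Omega)+H(u_{S_3}|\Omega)\\
&\le L\Big(2\sum_l\E|S_l|-\E|C|+O(\eta M)\Big).
\end{align*}
Since $H(u_S|\Omega)\ge L(\E|T_1(S)|-O(\eta M))$, we get \eqref{eq:c2}.
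\end{IEEEproof}

The last lemma says that tests with different names are nearly uncorrelated. Its proof uses the chain rule in the manner of \cite{Raz98}.
\begin{lem}\label{lem:dec}
Let $F\subseteq[M]$ be a function of Alice's view. For every $\tP$,
\begin{align*}
\Big|\E\sum_{j\in F}h_j\Big|=O\big(((D/M)^{1/4}+\eta)M\big).
\end{align*}
The same bound holds for $|\E\sum_{j\in F}h_jh_{\pi(j)}|$ if $\pi:[M]\to[M]$ is a fixed map and $u_j\ne u_{\pi(j)}$ for all $j\in F$.
\end{lem}
\begin{IEEEproof}
We may assume $D\le M$. For the first claim, let $\pi$ be arbitrary. Let $K=\lfloor\sqrt{DM}\rfloor+1$, and let $J_1,\dots,J_K$ be independent, uniform on $[M]$, and independent of the views. Let $Z_k$ consist of $J_k$, $\1[J_k\in F]$, and both provers' names at $J_k$ and $\pi(J_k)$. By the chain rule, for some $k<K$ the conditional divergence of $Z_{k+1}$ given $Z^k$, between $\tP$ and $P$, is at most $\sqrt{D/M}$.

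Each expectation in the statement equals $M$ times the mean of a function of $Z_{k+1}$ bounded by $1$. By Pinsker's inequality, we may replace the conditional law of $Z_{k+1}$ by its law under $P$, at a cost $O((D/M)^{1/4})$ in this mean. Under $P$, the views are independent given $Z^k$. For each $j$, the event that neither $u_j$ nor $v_j$ is heavy then contributes at most $\eta$, by \eqref{eq:h1} or \eqref{eq:h2}. By \eqref{eq:heavy} and \eqref{eq:reveal} with $\Omega=J^k$ and $\Lambda=(2|\cU|^2)^k$, the complementary event has average probability $O(k/M+\eta)$. Finally, $k/M\le\sqrt{D/M}$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Proposition \ref{pro:conv}]
Suppose that \eqref{eq:conv} fails. We shall construct a finite action in which fewer than a fraction $\lambda$ of the points are not accepted. Put $\zeta=\sqrt\eps$.

\paragraph{Change of measure}
Choose the value $w=(1+\beta)M/2$ of $|W|$ that contributes most to the left side of \eqref{eq:conv}. Let $\tP$ be $P$ conditioned on $|W|=w$. Then
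\begin{align*}
e^{-D}(1+\eps)^w(1-\eps)^{M-w}\ge\frac{(1+\eps^2-2\eps^3)^{M/2}}{M+1},
\end{align*}
and taking logarithms gives
\begin{align}
D\le(\eps\beta-\eps^2+O(\eps^3))M.\label{eq:D}
\end{align}
In particular, $\beta>0$ and $D\le\eps M$.

Apply Lemma \ref{lem:sample} with $\cI=[M]$. The choice $\theta=0$, $K=\lfloor2\eps M\rfloor$ gives $2\ln(1+\beta)-\beta\le O(\eps)$. Since $\ln(1+\beta)\ge\beta\ln2$, we have $\beta=O(\eps)$. Next choose $\theta=\zeta$ and $K_0=\lfloor\eps M\rfloor$ samples. The first two terms of \eqref{eq:sample} now match \eqref{eq:D} up to $O(\eps^3M)$. Also $t(k)\le2k+O(\eta M)$ by \eqref{eq:c1}. Therefore
\begin{align*}
\sum_{k<K_0}|2k-t(k)|=O(\zeta K_0^2).
\end{align*}
For each $k$, we have $\sum_K\Pr(\mathrm{Bin}(K,1/3)=k)=3$. By averaging, we can thus fix $K\in[K_0/2,K_0)$ such that
\begin{align}
t(K)\ge2K-O(\zeta K),\qquad\E\,t(\mathrm{Bin}(K,1/3))\ge2K/3-O(\zeta K).\label{eq:tight}
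\end{align}
Note that $\eta M=O(\zeta K)$.

\paragraph{Each sample determines two tests}
For $C\subseteq[K]$, write $T[C]=T(\{J_k:k\in C\})$, and define $T_p[C]$ in the same way. Put $T^*=T[[K]]$. Let $(B_1,B_2,B_3)$ be a uniformly random ordered partition of $[K]$, independent of $(\tX,\tY,J^K)$.

By \eqref{eq:tight} and \eqref{eq:c2}, the sets $T[B_l]$ have pairwise intersections of expected size $O(\zeta K)$. Their union therefore has expected size at least $2K-O(\zeta K)$, as does $T^*$. Then \eqref{eq:c1} yields
\begin{align}
\E\Big|T^*\triangle\bigcup_lT[B_l]\Big|=O(\zeta K),\qquad
\E\sum_{i\in T^*}\Big(\sum_l\1[i\in T[B_l]]-1\Big)^2=O(\zeta K).\label{eq:once}
\end{align}

We now use a Fourier computation like the one in Kalai's proof of Arrow's theorem \cite{Kal02}. Fix $(\tX,\tY,J^K)$ and $i\in T^*$, and let $f(C)=\1[i\in T[C]]$. The indicators $\1[k\in B_1]$ and $\1[k\in B_2]$ have correlation $-1/2$. Hence
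\begin{align*}
e_i:=\E\Big(\sum_lf(B_l)-1\Big)^2&=(3\hat f(\emptyset)-1)^2+3\sum_{C\ne\emptyset}\big(1+2(-\tfrac12)^{|C|}\big)\hat f(C)^2\\
&\ge(3\hat f(\emptyset)-1)^2+\frac94\sum_{|C|\ge2}\hat f(C)^2.
\end{align*}
By Theorem \ref{thm:fkn}, $f$ is $O(e_i)$-close to a Boolean function of at most one coordinate. Such a function has mean $0$, $1/3$, $2/3$ or $1$. If $e_i$ is below an absolute constant, the mean must be $1/3$. So there is a $k$ with $\Pr(f(B_1)\ne\1[k\in B_1])=O(e_i)$; for larger $e_i$ this holds trivially.

Assign $i$ to one such $k$. This partitions $T^*$ into sets $\Delta_1,\dots,\Delta_K$ that depend only on $(\tX,\tY,J^K)$. Write $\Delta(C)=\bigcup_{k\in C}\Delta_k$. By \eqref{eq:c1} and \eqref{eq:tight}, $\E|T_p[B_1]\setminus T[B_1]|=O(\zeta K)$. Together with \eqref{eq:once}, this gives
\begin{align}
\E|T_p[B_1]\triangle\Delta(B_1)|=O(\zeta K),\qquad p=1,2.\label{eq:dict}
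\end{align}

To control the individual sizes, let $R=\{k:|\Delta_k|\ge3\}$ and
\begin{align*}
e_+=\E\sum_{k\in R}(|\Delta_k|-2),\qquad e_-=\E\sum_{k\notin R}(2-|\Delta_k|).
\end{align*}
By \eqref{eq:tight}, $e_-\le e_++O(\zeta K)$. Put $B'_l=(B_l\cap R)\cup(B_1\setminus R)$. Given $(\tX,\tY,J^K)$, each $B'_l$ has the law of $B_1$, so \eqref{eq:dict} holds for it. The union of these sets is $B'=R\cup(B_1\setminus R)$, and \eqref{eq:c1} gives $\E|\Delta(B')|\le2\E|B'|+O(\zeta K)$. This says that $e_+\le e_-/3+O(\zeta K)$. We conclude that
\begin{align}
\E\sum_k\big||\Delta_k|-2\big|=e_++e_-=O(\zeta K).\label{eq:two}
\end{align}

\paragraph{Both provers can find the partner of a test}
For $k\in C\subseteq[K]$, let $\Delta^p_k(C)$ be the set of $i\in[M]$ such that
\begin{align*}
\Pr\big(\1[i\in T_p[C']]\ne\1[k\in C']\big)<1/4,
\end{align*}
where the probability is over a uniform subset $C'$ of $C$. This set depends only on the view of prover $p$ and on the samples indexed by $C$.

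Put $B=B_1\cup B_2$. Given $B$, the set $B_1$ is a uniform subset of $B$. As a function of $B_1$, the indicator $\1[i\in\Delta(B_1)]$ is either zero or $\1[k\in B_1]$ for some $k\in B$. Any two of these functions disagree with probability $1/2$. Suppose that $\1[i\in T_p[B_1]]$ differs from $\1[i\in\Delta(B_1)]$ with conditional probability below $1/4$. Then $i$ lies in no set $\Delta_k^p(B)\triangle\Delta_k$ with $k\in B$. Every other $i$ lies in at most two of these sets. By Markov's inequality and \eqref{eq:dict},
\begin{align}
\E\sum_{k\in B}|\Delta^p_k(B)\triangle\Delta_k|=O(\zeta K).\label{eq:local}
\end{align}

Let $\Omega_0=(B,(J_k)_{k\in B})$. For any $j\in[M]$, append $j$ to these samples under a new index $k$, and let $\pi_p(j)$ be the least element of $\Delta^p_k(B\cup\{k\})\setminus\{j\}$. If this set is empty, take the least element of $[M]\setminus\{j\}$. The map $\pi_1$ is a function of $(\tX,\Omega_0)$, and $\pi_2$ is a function of $(\tY,\Omega_0)$. Neither has a fixed point.

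Call $k\in B_3$ \emph{good} if $\Delta^1_k(B\cup\{k\})=\Delta^2_k(B\cup\{k\})=\Delta_k$ and $|\Delta_k|=2$. The law of $B\cup\{k\}$ given $k\notin B$ is the law of $B$ given $k\in B$. So, by \eqref{eq:two} and \eqref{eq:local}, the expected number of indices in $B_3$ that are not good is $O(\zeta K)$. For good $k$, we have $\pi_1(J_k)=\pi_2(J_k)\in\Delta_k\subseteq W$, and these values are distinct.

Given $(\tX,\tY,\Omega_0)$, the $J_k$ with $k\in B_3$ are independent and uniform on $W$. Moreover, $|B_3|\ge K/4$ with probability tending to one as $n\to\infty$. It follows that
\begin{align}
\E\big|\{j\in W:\pi_1(j)\ne\pi_2(j)\text{ or }\pi_1(j)\notin W\}\big|=O(\zeta M).\label{eq:partner}
\end{align}

We also need to know that $\pi_1$ has small fibers. Let $\Theta=\lceil\eps^{-3/4}\rceil$ and
\begin{align*}
W'=\{j\in W:|W\cap\pi_1^{-1}(\pi_1(j))|>\Theta\}.
\end{align*}
Say that $k\in B_3$ collides if $\pi_1(J_k)=\pi_1(J_{k'})$ for another $k'\in B_3$. The number of colliding indices is at most twice the number that are not good. If $J_k\in W'$ and $|B_3|\ge K/4$, then $k$ collides with probability at least $1-(1-\Theta/M)^{K/4-1}$, which is at least a constant times $\eps\Theta$. Hence
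\begin{align}
\E|W'|=O(\zeta M/(\eps\Theta))=O(\eps^{1/4}M).\label{eq:fiber}
\end{align}

\paragraph{Partners lie in short fixed lists}
We have
\begin{align*}
D_0:=D(P_{\tX\tY|\Omega_0}\|P|P_{\Omega_0})=D+I(\tX,\tY\wedge\Omega_0)\le D+K\ln(M/w)\le2\eps M.
\end{align*}
Let $\ell=\lceil\eps^{-1/10}\rceil$. Given $(\tX,\Omega_0)$, draw $\ell$ further independent copies $\tY^{(1)},\dots,\tY^{(\ell)}$ of $\tY$, and put $\Omega=(\Omega_0,\tY^{(1)},\dots,\tY^{(\ell)})$. Each copy costs at most one soft Markov constraint. By conditional independence and \eqref{eq:soft},
\begin{align}
D_1:=D(P_{\tX\tY|\Omega}\|P|P_\Omega)\le D_0+\ell\,I(\tX\wedge\tY|\Omega_0)\le(\ell+1)D_0=O(\eps^{9/10}M).\label{eq:D1}
\end{align}

Write $\pi=\pi_1$. Let $\pi^{(l)}$ be the map $\pi_2$ computed from $\tY^{(l)}$, where $\tY^{(0)}=\tY$. Put $A_l=\{j:\pi(j)=\pi^{(l)}(j)\}$ and $A=A_1\cup\dots\cup A_\ell$. The sets $A_0,\dots,A_\ell$ are exchangeable, so $\E|A_0\setminus A|\le M/(\ell+1)$. With \eqref{eq:partner}, this gives
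\begin{align}
\E|W\setminus A|=O(\eps^{1/10}M).\label{eq:list}
\end{align}
Given $\Omega$, the maps $\pi^{(1)},\dots,\pi^{(\ell)}$ are fixed, while $\pi$ and $A$ are functions of Alice's view. Below, we apply Lemmas \ref{lem:select} and \ref{lem:dec} for each value of $\Omega$ and average. By concavity, their bounds hold with $D_1$ in place of $D$.

\paragraph{Partners have equal names}
Let $F=\{j\in A:u_j\ne u_{\pi(j)}\}$. Split $F$ into $\ell$ parts according to the least $l\ge1$ with $j\in A_l$. Lemma \ref{lem:dec} and \eqref{eq:D1} give
\begin{align*}
\Big|\E\sum_{j\in F}h_j\Big|+\Big|\E\sum_{j\in F}h_jh_{\pi(j)}\Big|=O(\ell\eps^{9/40}M)=O(\eps^{1/8}M).
\end{align*}
Sum the identity
\begin{align*}
1-h_{\pi(j)}=(1+h_j)(1-h_{\pi(j)})-h_j+h_jh_{\pi(j)}
\end{align*}
over $j\in F$, and bound the first term on the right by \eqref{eq:partner}. We obtain
\begin{align}
\E|\{j\in F:\pi(j)\notin W\}|=O(\eps^{1/8}M).\label{eq:FW}
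\end{align}

Put $\varphi_i=|F\cap\pi^{-1}(i)|$. Apply Lemma \ref{lem:select} to the sets $\{i:\varphi_i\ge b\}$ for $b=1,\dots,\Theta$, and add the results. By \eqref{eq:D1} and \eqref{eq:FW},
\begin{align*}
\E\sum_i\min\{\varphi_i,\Theta\}\le10\,\E\sum_{i\notin W}\varphi_i+O(\Theta(D_1+\eta M))=O(\eps^{1/8}M).
\end{align*}
Since $|F\cap W|\le\sum_i\min\{\varphi_i,\Theta\}+|W'|$, the bound \eqref{eq:fiber} gives $\E|F\cap W|=O(\eps^{1/8}M)$.

Let $F'=[M]\setminus(A\setminus F)$. By \eqref{eq:list}, $\E|F'\cap W|=O(\eps^{1/10}M)$. We have $|F'|=2|F'\cap W|-\sum_{j\in F'}h_j$, so one more use of Lemma \ref{lem:dec} yields
\begin{align}
\E|F'|=O(\eps^{1/10}M).\label{eq:equal}
\end{align}
Every $j\notin F'$ satisfies $u_j=u_{\pi(j)}$ and $\pi(j)\in\{\pi^{(1)}(j),\dots,\pi^{(\ell)}(j)\}$.

\paragraph{Construction of the action}
Fix a value of $\Omega$. A \emph{pattern} is a set of tests together with a choice, for each test $j$ in the set, of one of $\pi^{(1)}(j),\dots,\pi^{(\ell)}(j)$. There are at most $(\ell+1)^M$ patterns. Joining each $j$ to its choice gives a loopless graph on the tests. Call a component \emph{proper} if it has the form $\{(a,g),(b,g^{-1})\}$. For each $g\in\Sigma$, the proper components define a partial injection $a\mapsto b$. Extend it to a permutation of $[n]$ by a fixed rule. This gives a finite action that depends only on the pattern.

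Call Alice's view \emph{bad} if, for some pattern, one of the following holds.
\begin{enumerate}
\item Her names are constant on every component, and more than $\eps M$ tests lie in improper components of size at least two.
\item For some $\gamma\in\Gamma$, more than $\eps n$ points satisfy $a\cdot\gamma\ne a$ and $z_{a\cdot\gamma}=z_a$.
\end{enumerate}
Tests with the same name have the same generator up to inversion, and those with the same generator have the same salt. Hence an improper component of size $k\ge2$ with a constant name forces at least $\max\{1,k-2\}\ge k/3$ independent equalities among the salts. In the second case, a set of $k$ such points forces at least $k/2$ independent equalities among the identifiers. By admissibility and \eqref{eq:N}, for large $n$,
\begin{align*}
P(X\text{ is bad})\le e^M(\ell+1)^M\big(N^{-\eps M/3}+|\Gamma|2^nm^{-\eps n/2}\big)\le e^{-M}.
\end{align*}
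Apply the second bound in \eqref{eq:dv} and average over $\Omega$. It shows that $\tX$ is bad with probability at most $(D_1+\ln2)/M<1/2$.

By \eqref{eq:equal} and Markov's inequality, there is an outcome in which $\tX$ is not bad and $|F'|=O(\eps^{1/10}M)$. Take the pattern given by $\pi$ on $[M]\setminus F'$, and its action. The names are constant on the components, so all but $O(\eps^{1/10}M)$ tests lie in proper components.

If $(a,g)$ lies in a proper component, with $g\in\Sigma^\pm$, then equality of the names gives
\begin{align}
c_a(g\gamma)=c_{a\cdot g}(\gamma)\qquad\text{whenever }\gamma,g\gamma\in\Gamma.\label{eq:shift}
\end{align}
Discard every point $a$ for which some test at some $a\cdot\gamma$, $\gamma\in\Gamma$, is outside the proper components. Discard also every $a$ with $a\cdot\gamma\ne a$ and $z_{a\cdot\gamma}=z_a$ for some $\gamma\in\Gamma$. This removes $O(d|\Gamma|\eps^{1/10}n)$ points, which is fewer than $\lambda n$ by \eqref{eq:eps}.

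Let $a$ be a remaining point. Applying \eqref{eq:shift} along the letters of a reduced word $\gamma\in\Gamma$ gives $c_a(\gamma)=c_{a\cdot\gamma}(1)=z_{a\cdot\gamma}$. Thus
\begin{align*}
\{\gamma\in\Gamma:a\cdot\gamma=a\}=c_a^{-1}(z_a),
\end{align*}
which belongs to $\cF$ because Alice's answers are valid. Every remaining point is therefore accepted. This contradicts Theorem \ref{thm:bclv}.
\end{IEEEproof}

\subsection{Deterministic Predicate}\label{sec:det}
It remains to move the verifier's randomness into the questions. This needs an argument, since additional questions can help the provers under repetition.

Let the values of $\sV$ in \eqref{eq:pred} be multiples of $1/q$. For a small $\xi>0$, take an integer $b\ge\xi^{-3}e^{1/\xi}$. In the game $G$, Alice additionally receives a uniform function $\phi:[b]\to[q]$, and Bob additionally receives a uniform index $\iota\in[b]$. The verifier accepts if and only if $\phi(\iota)\le q\sV$. The provers may ignore the new questions, so $\omega_\infty(G)\ge\omega_\infty(G_0)$.

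Conversely, fix a strategy for $G^n$ with winning probability $e^{-D}>0$. Let $P$ be the law of all questions and answers, and let $\tP$ be $P$ conditioned on winning, so that $D(\tP\|P)=D$. Let $Z$ consist of the original questions and all answers. Under $P$, the Markov chain $\phi^n-Z-\iota^n$ holds. Put $\Omega_a=(Z,\phi^{a-1},\iota^{a-1})$. By \eqref{eq:soft} and the chain rule,
\begin{align}
D\ge D(\tP_Z\|P_Z)+\sum_{a=1}^nI(\phi_a\wedge\iota_a|\Omega_a),\label{eq:det}
\end{align}
where the mutual information is taken under $\tP$.

Given $\Omega_a$, let $e_a$ and $e'_a$ be the divergences of the laws of $\phi_a$ and $\iota_a$ from uniform. The chain rule gives
\begin{align*}
\sum_a\E(e_a+e'_a)\le D+n\ln(|\cA_1||\cA_2|).
\end{align*}
We claim that under the product of these two laws, copy $a$ is won with probability at most $\sV_a+O(\xi(1+e_a+e'_a))$. This is trivial if $e_a>1/\xi$. Otherwise, the divergences of the coordinates of $\phi_a$ from uniform sum to at most $1/\xi$. By Pinsker's inequality, at most $\xi^{-3}$ coordinates are farther than $\xi$ from uniform in total variation. By \eqref{eq:dv}, $\iota_a$ hits one of them with probability at most $\xi(e'_a+\ln2)$. This proves the claim.

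Under $\tP$, copy $a$ is always won, and in particular $\sV_a\ge1/q$. Hence
\begin{align*}
I(\phi_a\wedge\iota_a|\Omega_a)\ge-\E\ln\sV_a-O\big(q\xi\,\E(1+e_a+e'_a)\big).
\end{align*}
Thus the soft Markov constraint pays for the verifier's coins. Since $P_Z$ comes from a randomized strategy for $G_0^n$, \eqref{eq:dv} gives
\begin{align*}
D(\tP_Z\|P_Z)-\E\ln\prod_a\sV_a\ge-\ln\omega(G_0^n)\ge-n\ln\omega_\infty(G_0).
\end{align*}
Substituting into \eqref{eq:det}, we get $D\ge-n\ln\omega_\infty(G_0)-C\xi(n+D)$, where $C=O(q(1+\ln(|\cA_1||\cA_2|)))$. Therefore
\begin{align*}
\omega_\infty(G)\le e^{C\xi}\,\omega_\infty(G_0)^{1/(1+C\xi)}.
\end{align*}
Choose a rational $\xi$ with $e^{C\xi}\kappa_2^{1/(1+C\xi)}<(\kappa_1+\kappa_2)/2$. All the choices are effective, so Theorem \ref{thm:main} holds with $\alpha_1=\kappa_1$ and $\alpha_2=(\kappa_1+\kappa_2)/2$.\hfill$\blacksquare$

\section{Application to the Multiple Access Channel}\label{sec:mac}
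\subsection{Strong Converse Exponent of the MAC}
Let $\sW$ be a two-user discrete memoryless MAC with rational transition probabilities. Let $R_1,R_2$ be logarithms of positive integers. A code of length $n$ has two separate encoders, for independent uniform messages from sets of sizes $e^{nR_1}$ and $e^{nR_2}$, and one decoder. Let $P_{\mathrm c}^{(n)}$ be the largest probability that such a code recovers both messages. The strong converse exponent is
\begin{align*}
E(R_1,R_2|\sW)=\lim_{n\to\infty}-\frac1n\ln P_{\mathrm c}^{(n)},
\end{align*}
where the limit exists by concatenation of codes.

\subsection{The MAC and Two-Prover Games}
We let each sender transmit a question together with an answer, and let the channel erase when the verifier rejects. A code is more general than a strategy: it may reuse a question sequence, and it may correct erasures. The slack in the definition of admissibility handles the first freedom, and the length of the salts limits the second.

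\begin{thm}\label{thm:mac}
For every constant $C$, no algorithm, given $(\sW,e^{R_1},e^{R_2})$, outputs $E(R_1,R_2|\sW)$ within additive error $C$.
\end{thm}
\begin{IEEEproof}
Start from the game $G_0$. The inputs of the first user are Alice's questions with valid answers, and those of the second user are Bob's questions with answers. The output is the pair of questions with probability $\sV$, and an erasure otherwise. Put $R_p=\ln|\cQ_p|$. A strategy with valid answers is a code whose messages are the question sequences. So $E(R_1,R_2|\sW)\le-\ln\kappa_1$ if the machine halts.

Suppose that it does not halt, and fix a code of large length $n$. We split the correct probability according to the set $S\subseteq[n]$ of erased positions. Each output sequence is decoded to one pair of messages, so it contributes at most $(|\cQ_1||\cQ_2|)^{-n}$. A set $S$ therefore contributes at most $(|\cQ_1||\cQ_2|)^{-|S|}\le N^{-2d|S|}$. By \eqref{eq:N}, all sets with $|S|>\eta n$ together contribute at most $2^ne^{-2M}\le e^{-M}$.

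Now fix $S$ with $|S|\le\eta n$. Call a message \emph{crowded} if more than $e^{M/2}$ messages of the same user have its question sequence. The crowded messages of user $p$ use at most $e^{-M/2}|\cQ_p|^n$ question sequences. Counting outputs again, the pairs with a crowded message contribute at most $2e^{-M/2}$.

If the uncrowded messages of some user form a fraction below $e^{-M/2}$, the remaining pairs contribute at most $e^{-M/2}$. Otherwise, the codewords of two independent uniform uncrowded messages have an admissible law $P$. Every input pair has $\sV\ge((1-\eps)/(1+\eps))^d\ge e^{-d}$. By Proposition \ref{pro:conv}, the remaining pairs contribute at most
\begin{align*}
\E_P\prod_{a\notin S}\sV_a\le e^{\eta M}\,\E_P\prod_{a=1}^n\sV_a\le e^{\eta M}\kappa_2^n.
\end{align*}
There are $e^{O(n\eta\ln(1/\eta))}$ such sets $S$, and $e^{-M/2}\le\kappa_2^n$. Since $\ln(\kappa_1/\kappa_2)\ge d\eps^3/4$, we obtain
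\begin{align*}
E(R_1,R_2|\sW)\ge-\ln\kappa_2-O(d\eps^4\ln(1/\eps))\ge-\ln\kappa_1+d\eps^3/8.
\end{align*}
Finally, treating $k$ channel uses as one multiplies the rates and the exponent by $k$. If $kd\eps^3/8>2C$, an approximation within $C$ decides whether the machine halts.
\end{IEEEproof}

\section{Conclusion}\label{sec:concl}
The amortized value of a classical two-prover game and the strong converse exponent of the MAC are both uncomputable. The accounting of the soft Markov constraint that gave exact formulas in \cite{TW22,Wat25} here gives a bound whose near-equality cases encode an undecidable problem. The additive gap in Theorem \ref{thm:main} depends on the machine, so we have not ruled out computing $\omega_\infty(G)$ within a fixed additive error. The question also remains open for projection games and unique games.

\begin{thebibliography}{99}
\bibitem{Ahl71} R. Ahlswede, ``Multi-way communication channels,'' in \emph{Proc. 2nd Int. Symp. Inf. Theory}, 1971.
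\bibitem{Ahl82} R. Ahlswede, ``An elementary proof of the strong converse theorem for the multiple-access channel,'' \emph{J. Combin. Inform. System Sci.}, vol. 7, 1982.
\bibitem{Amb26} A. Ambainis, ``Optimal bounds on the classical value of the repeated CHSH game,'' arXiv:2608.16439.
\bibitem{Ari73} S. Arimoto, ``On the converse to the coding theorem for discrete memoryless channels,'' \emph{IEEE Trans. Inf. Theory}, vol. 19, 1973.
\bibitem{BHH08} B. Barak, M. Hardt, I. Haviv, A. Rao, O. Regev, and D. Steurer, ``Rounding parallel repetitions of unique games,'' in \emph{Proc. FOCS}, 2008.
\bibitem{BCLV24} L. Bowen, M. Chapman, A. Lubotzky, and T. Vidick, ``The Aldous--Lyons conjecture I: Subgroup tests,'' arXiv:2408.00110.
\bibitem{BCV25} L. Bowen, M. Chapman, and T. Vidick, ``The Aldous--Lyons conjecture II: Undecidability,'' arXiv:2501.00173.
\bibitem{BS16} M. Braverman and J. Schneider, ``Information complexity is computable,'' in \emph{Proc. ICALP}, 2016.
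\bibitem{CG14} M. Cheraghchi and V. Guruswami, ``Non-malleable coding against bit-wise and split-state tampering,'' in \emph{Proc. TCC}, 2014.
\bibitem{CG88} B. Chor and O. Goldreich, ``Unbiased bits from sources of weak randomness and probabilistic communication complexity,'' \emph{SIAM J. Comput.}, vol. 17, 1988.
\bibitem{DS14} I. Dinur and D. Steurer, ``Analytical approach to parallel repetition,'' in \emph{Proc. STOC}, 2014.
\bibitem{Due81} G. Dueck, ``The strong converse to the coding theorem for the multiple-access channel,'' \emph{J. Combin. Inform. System Sci.}, vol. 6, 1981.
\bibitem{DK79} G. Dueck and J. K\"orner, ``Reliability function of a discrete memoryless channel at rates above capacity,'' \emph{IEEE Trans. Inf. Theory}, vol. 25, 1979.
\bibitem{Fei91} U. Feige, ``On the success probability of the two provers in one-round proof systems,'' in \emph{Proc. Structure in Complexity Theory}, 1991.
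\bibitem{FL92} U. Feige and L. Lov\'asz, ``Two-prover one-round proof systems: Their power and their problems,'' in \emph{Proc. STOC}, 1992.
\bibitem{FV02} U. Feige and O. Verbitsky, ``Error reduction by parallel repetition---a negative result,'' \emph{Combinatorica}, vol. 22, 2002.
\bibitem{FKN02} E. Friedgut, G. Kalai, and A. Naor, ``Boolean functions whose Fourier transform is concentrated on the first two levels,'' \emph{Adv. Appl. Math.}, vol. 29, 2002.
\bibitem{GKS16} B. Ghazi, P. Kamath, and M. Sudan, ``Decidability of non-interactive simulation of joint distributions,'' in \emph{Proc. FOCS}, 2016.
\bibitem{GE09} W. Gu and M. Effros, ``A strong converse for a collection of network source coding problems,'' in \emph{Proc. ISIT}, 2009.
\bibitem{Hol09} T. Holenstein, ``Parallel repetition: Simplification and the no-signaling case,'' \emph{Theory Comput.}, vol. 5, 2009.
\bibitem{JNV20} Z. Ji, A. Natarajan, T. Vidick, J. Wright, and H. Yuen, ``MIP$^*$=RE,'' arXiv:2001.04383.
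\bibitem{Kal02} G. Kalai, ``A Fourier-theoretic perspective on the Condorcet paradox and Arrow's theorem,'' \emph{Adv. Appl. Math.}, vol. 29, 2002.
\bibitem{Lia72} H. Liao, ``Multiple access channels,'' Ph.D. dissertation, University of Hawaii, 1972.
\bibitem{Nay14} P. Nayar, ``FKN theorem on the biased cube,'' \emph{Colloq. Math.}, vol. 137, 2014.
\bibitem{Oo18} Y. Oohama, ``Exponential strong converse for source coding with side information at the decoder,'' \emph{Entropy}, vol. 20, 2018.
\bibitem{Raz98} R. Raz, ``A parallel repetition theorem,'' \emph{SIAM J. Comput.}, vol. 27, 1998.
\bibitem{STW20} M. Sudan, H. Tyagi, and S. Watanabe, ``Communication for generating correlation: A unifying survey,'' \emph{IEEE Trans. Inf. Theory}, vol. 66, 2020.
\bibitem{TW22} D. Takeuchi and S. Watanabe, ``Tight exponential strong converse for source coding problem with encoded side information,'' arXiv:2209.10275.
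\bibitem{TW20} H. Tyagi and S. Watanabe, ``Strong converse using change of measure arguments,'' \emph{IEEE Trans. Inf. Theory}, vol. 66, 2020.
\bibitem{Wat25} S. Watanabe, ``Tight exponential strong converses for lossy source coding with side-information and distributed function computation,'' arXiv:2504.16380.
\end{thebibliography}
\end{document}
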